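\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\sgn}{sgn}

\title{Stability of Max-Weight at Critical Load and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Max-Weight, or backpressure, routing rule is known to keep queues bounded in adversarial dynamic networks whose load is strictly below capacity. At critical load, this is known for a single commodity, and for fixed traffic in a fixed network \cite{AJS}. We settle the remaining case. For any number of commodities, adversarial injections and adversarial link capacities, Max-Weight is stable whenever some offline schedule is. The queue bound is linear in the offline backlog. It holds for every weight exponent $\beta>0$, and under arbitrary interference constraints with finitely many rates. For $\beta=1$ and $N$ queues without interference, the worst-case factor is $2^{\Theta(N)}$, already for two commodities. The proof treats the difference between the online and offline queues as a robust perceptron trajectory, and extends perceptron cycling to nonlinear scores and to increments with costs. We give two further applications. With sufficiently large finite buffers, backpressure attains the offline throughput up to an additive constant, even in overload. For $\alpha$-fair bandwidth sharing, full state space collapse holds for all $\alpha>0$, including the range $\alpha<1$ left open by Shah, Tsitsiklis, and Zhong \cite{STZ}.
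\end{abstract}

\section{Introduction}\label{sec:intro}

In multicommodity routing, data is injected into a network and must be forwarded to its destinations over links of limited capacity. The network is a finite directed graph with $m\geq1$ edges and no loops. There are finitely many commodities, each with a set of destination nodes. A \emph{queue} is a pair $(v,k)$ in which the node $v$ is not a destination of the commodity $k$. Let $N$ be the number of queues and $Q_t\in\R^N$ the vector of their lengths at the start of round $t$.

Sending one unit from the queue $(v,k)$ along $e=(v,w)$ changes this vector by the \emph{move} $\one_{w,k}-\one_{v,k}$. Here $\one_i$ is a unit vector, and the first term is omitted if $w$ is a destination of $k$. Let $M_e$ consist of all moves along $e$ and the zero vector.

In round $t$, an adversary chooses an injection vector $a_t\in\R^N_{\geq0}$ and a nonempty set $\mathcal R_t\subset[0,1]^m$ of available rate vectors. We assume that there is a finite set $D$ with
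\begin{equation}\label{eq:rates}
 \mathcal R_t-\mathcal R_t\subseteq D\qquad\text{for all }t\geq0.
\end{equation}
This covers two standard models. In a network \emph{without interference}, $\mathcal R_t$ consists of one vector of arbitrary real capacities, and $D=\{0\}$. In a wireless network with finitely many transmission rates, $\mathcal R_t$ can describe any time-varying interference pattern.

The Max-Weight rule of Tassiulas and Ephremides \cite{TE} selects on each edge a commodity with the largest queue differential. It then uses a rate vector that maximizes the sum of rates times differentials. Its analysis rests on the potential $\norm{Q_t}^2$, where $\norm{\cdot}$ is the Euclidean norm. Each round contributes an error term to this potential, and spare capacity is needed to pay for the errors. At \emph{critical load} there is no spare capacity, and the argument gives only $\norm{Q_t}=O(\sqrt t)$.

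Boundedness at critical load was proved for one commodity by Awerbuch, Berenbrink, Brinkmann, and Scheideler \cite{ABBS} and by Anshelevich, Kempe, and Kleinberg \cite{AKK}. For several commodities, Andrews, Jung, and Stolyar \cite{AJS} proved stability in two cases: adversarial dynamic networks below capacity, and fixed traffic in a fixed network at capacity. This leaves the question whether Max-Weight is stable for \emph{adversarial multicommodity traffic at critical load}. To our knowledge, it has remained open even for static networks. We answer it affirmatively.

We allow power weights and imperfect decisions. Fix $\beta>0$ and put
\[
 f(z)_i:=\sgn(z_i)|z_i|^\beta,\qquad
 \gamma:=\min\{\beta,1\},\qquad
 \omega(h,z):=h^\gamma(h+\norm z)^{\beta-\gamma}.
\]
The standard rule has $\beta=1$, so that $f(z)=z$ and $\omega(h,z)=h$. In general, H\"older continuity for $\beta\leq1$ and the mean value theorem for $\beta>1$ give a constant $c_f=c_f(N,\beta)$ with
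\begin{equation}\label{eq:modulus}
 \norm{f(z')-f(z)}\leq c_f\,\omega(h,z)
 \qquad\text{whenever }\norm{z'-z}\leq h.
\end{equation}

\begin{definition}[feasible adversary and approximate Max-Weight run]\label{def:run}
Put
\[
 Y_t:=\conv\Bigl\{\sum_e r_eb_e:\ r\in\mathcal R_t,\ b_e\in M_e\text{ for all }e\Bigr\}.
\]
The adversary is \emph{$B$-feasible} if there are $y_t\in Y_t$ such that
\begin{equation}\label{eq:feasible}
 P_t:=\sum_{s<t}(a_s+y_s)\quad\text{satisfies}\quad
 \norm{P_t}_\infty\leq B\qquad\text{for all }t\geq0.
\end{equation}
For $\theta\geq0$, a \emph{$\theta$-approximate Max-Weight run} is a sequence with
\[
 Q_{t+1}=Q_t+\sum_e x_eb_e+a_t,
\]
where the choices $b_e\in M_e$, $r\in\mathcal R_t$ and $x_e\in[0,r_e]$ of round $t$ satisfy the following conditions, with $W_e:=-\ip{f(Q_t)}{b_e}$ and $\Delta_t:=\omega(\theta,Q_t)$:
\begin{enumerate}
\item[(M1)] $\ip{f(Q_t)}{b_e}\leq\ip{f(Q_t)}{b}+\Delta_t$ for all $e$ and all $b\in M_e$;
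\item[(M2)] $\sum_e r_eW_e\geq\sum_e r'_eW_e-\Delta_t$ for all $r'\in\mathcal R_t$;
\item[(M3)] $x_e=r_e$ whenever $W_e>\Delta_t$.
\end{enumerate}
\end{definition}

Feasibility is the weakest possible load condition. If any schedule keeps the queues bounded, even one that knows the future, then its transmissions satisfy \eqref{eq:feasible} for some $B$. The usual window condition asks that the data injected in $w$ consecutive rounds can be assigned to paths within the capacity offered in those rounds. It implies \eqref{eq:feasible} with $B=2wm$, since $P_t$ can be made to vanish after every $w$ rounds.

Condition (M3) lets an edge stay partly idle when its sender is nearly empty or its differential is small. By \eqref{eq:modulus}, a suitable fixed $\theta$ also covers decisions based on queue estimates with bounded error.

\subsection{Our main result}

\begin{theorem}[Stability at critical load]\label{thm:main}
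There is a constant $C$, depending only on the network with its commodities, on $D$, and on $\beta$, such that every $\theta$-approximate Max-Weight run against a $B$-feasible adversary satisfies
\[
 \sup_{t\geq0}\norm{Q_t}\leq C\bigl(1+\norm{Q_0}+B+\theta\bigr).
\]
\end{theorem}

Thus Max-Weight is stable on every input on which some schedule is stable. The rule does not need to know $B$.

For $\beta=1$ without interference, we also determine how the constant grows. The lower bound concerns the following concrete implementation. Let $\tau$ be an integer no smaller than the maximum out-degree. In the \emph{threshold rule}, each edge selects a commodity with the largest differential. It sends at full capacity if this differential is at least $\tau$, and is idle otherwise. The rule never overdraws a queue, and its runs are $\tau$-approximate.

\begin{theorem}[Explicit bounds]\label{thm:explicit}
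Let $\beta=1$ and consider networks without interference.
\begin{enumerate}
\item[(a)] Every $\theta$-approximate run against a $B$-feasible adversary satisfies
\[
 \sup_{t\geq0}\norm{Q_t}_\infty\leq\norm{Q_0}+5\cdot4^N(B+\theta+m).
\]
\item[(b)] For all integers $n,B\geq1$ and $\tau\geq3$, there is a static acyclic network with unit capacities, two commodities, $N=8n+2$ and $m=8n-4$, together with $B$-feasible periodic injections, on which every run of the threshold rule from $Q_0=0$ satisfies
\[
 \sup_{t\geq0}\norm{Q_t}_\infty\geq2^{n-1}(B+\tau).
\]
\end{enumerate}
\end{theorem}

The upper bounds come from two cycling theorems. The classical theorem of Block and Levin \cite{BL} says that a sequence $z_{t+1}=z_t+u_t$ is bounded if its increments lie in a finite set and have score $\ip{z_t}{u_t}\leq0$. Our first extension allows nonlinear scores. We write $\cone S$ for the set of nonnegative combinations of $S$, with $\cone\varnothing=\{0\}$. Scores are evaluated at the \emph{end} of a step, so no bound on step lengths is needed.

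\begin{theorem}[Cycling with nonlinear scores]\label{thm:nonlinear}
Let $U\subset\R^N$ be finite. Let $\varphi\colon\R^N\to\R$ be strictly convex, continuously differentiable, and positively homogeneous of degree $1+\beta$. There is $C=C(U,\varphi)$ such that, for every $B>0$, every sequence with
\[
 z_{t+1}-z_t\in\cone\{u\in U:\ip{\nabla\varphi(z_{t+1})}{u}\leq\omega(B,z_{t+1})\}
 \qquad\text{for all }t\geq0
\]
satisfies $\sup_t\norm{z_t}\leq C(\norm{z_0}+B)$.
\end{theorem}

The second extension attaches a cost $c$ to each increment $u$. It bounds the accumulated cost $\xi_t$ together with the state.

\begin{theorem}[Cycling with costs]\label{thm:cost}
Let $U\subset\Z^N\times\Z$ be finite, let $R\geq2$, and suppose that $\norm u\leq R$ for all $(u,c)\in U$. Let $B>0$ and $H\geq0$. Assume that either all costs $c$ are zero or $H>(R+1)(2R^2)^NB$. If
\[
 (z_{t+1}-z_t,\ \xi_{t+1}-\xi_t)\in
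 \cone\{(u,c)\in U:\ip{z_{t+1}}{u}+Hc\leq B\}
 \qquad\text{for all }t\geq0,
\]
then, for all $t\geq0$,
\[
 \norm{z_t}^2+2H(\xi_t-\xi_0)\leq\norm{z_0}^2+(2R)^{2N}B^2.
\]
\end{theorem}

For bounded increment weights, summing the one-step changes of $\norm{z_t}^2+2H\xi_t$ gives such an inequality with an error proportional to $t$. In Theorem~\ref{thm:cost}, the error does not grow with $t$.

\subsection{Proof technique}

Our starting point is the robust cycling theorem of Harks \cite{Harks}. When increments come from a finite set, a persistent score error $B$ enlarges the state bound by only $O(B)$, even along directions with no restoring drift. We apply this principle to
\[
 z_t:=Q_t-P_t,
\]
the difference between the online queues and the offline backlog. The injections cancel in this difference. Each remaining increment is a combination of vectors of the form ``online decision minus offline decision''. There are finitely many such vectors. Max-Weight makes their scores at $Q_t$ nonpositive, up to its tolerance, and replacing $Q_t$ by $z_{t+1}$ adds an error controlled by $B$.

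Harks's theorem does not apply directly. It requires approximate minimization of a linear score over one fixed set, while our adversary changes the available decisions in every round. We therefore adapt the two geometric steps of his proof, which go back to Block and Levin.

The first step is to cover a compact set of states by finitely many neighborhoods on which the signs of the relevant scores are fixed. We take neighborhoods cut out by raised tangent planes of $\varphi$. The maximum of these planes is a convex function that no admissible increment increases. This proves Theorem~\ref{thm:nonlinear}.

The second step is to reduce to the subspace spanned by the increments of nearly zero score, with thresholds chosen by induction on its dimension. We put all these subspaces into one Lyapunov function, of the form used by Graf \cite{Graf} in scattering theory. Normalizing the thresholds by lattice covolumes makes the constant singly exponential. This proves Theorem~\ref{thm:cost}.

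\subsection{Two further applications}

\paragraph{Exact throughput with finite buffers.}
Consider a network without interference and drop the load condition altogether. Some data may now have to be discarded. The \emph{threshold rule with buffer size $H$} starts empty and transmits by the threshold rule with $\tau=m$. After the transmissions of a round, each queue accepts injected data up to level $H$ and discards the rest.

We compare it with any offline schedule that starts empty, respects the capacities, may discard data anywhere, and holds at most $B$ in each queue at the end of each round. Known guarantees for balancing rules lose a fraction $\varepsilon$ of the throughput and use buffers proportional to $1/\varepsilon$ \cite{ABS}. We show that the loss rate is exactly zero beyond a finite buffer size.

\begin{theorem}[Exact throughput]\label{thm:throughput}
Let $H\geq16\cdot8^N(B+m)$. For all capacities and injections, the threshold rule with buffer size $H$ keeps every queue at most $H$. Up to any time, it discards at most $2^N(B+m)$ more data than the offline schedule, and it delivers at most $(N+1)H$ less.
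\end{theorem}

\paragraph{State space collapse for $\alpha$-fair bandwidth sharing.}
Let $A\in\{0,1\}^{J\times I}$ be a resource--route incidence matrix with no zero column. Fix capacities $\bar c\in\R^J_{>0}$, weights $\kappa\in\R^I_{>0}$, and $\alpha>0$. When route $i$ carries $n_i$ flows, the $\alpha$-fair allocation $\Lambda(n)$ maximizes
\[
 \sum_{i:\,n_i>0}\kappa_in_i^\alpha\frac{\Lambda_i^{1-\alpha}}{1-\alpha}
 \qquad\text{subject to}\qquad
 A\Lambda\leq\bar c,\quad\Lambda\geq0,\quad\Lambda_i=0\text{ if }n_i=0.
\]
For $\alpha=1$, the fraction is replaced by $\log\Lambda_i$. The flow counts form a Markov chain $X(t)$ whose $i$th coordinate increases by one at rate $\nu_i$ and decreases by one at rate $\mu_i\Lambda_i(X(t))$. Put $\rho_i:=\nu_i/\mu_i$, and let $\ell:=\max_j(A\rho)_j/\bar c_j$ be the load.

\begin{theorem}[Heavy-traffic bounds for all $\alpha>0$]\label{thm:fair}
Let $(\nu,\mu)$ range over a compact subset of $\R^{2I}_{>0}$. There is a constant $C$ such that, for all these parameters, all initial states $n$, and all $T,x>0$,
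\begin{equation}\label{eq:maximal}
 \mathbb P_n\Bigl(\sup_{t\leq T}\norm{X(t)}\geq x\Bigr)
 \leq C\,\frac{\norm n^2+T+\bigl((\ell-1)^+T\bigr)^2}{x^2}.
\end{equation}
If $\ell<1$, the stationary distribution satisfies $\mathbb E\norm X\leq C/(1-\ell)$.
\end{theorem}

For the heavy-traffic limit, suppose that $A$ has full row rank. Consider chains $X^r$, with $r\to\infty$, whose parameters $(\nu^r,\mu^r)$ converge to a positive limit $(\nu,\mu)$ and for which $r(A\rho^r-\bar c)$ converges. Put $\widehat X^r(t):=X^r(r^2t)/r$. For $w\in\R^J_{\geq0}$, let $\Pi(w)$ be the minimizer of $\sum_i\kappa_in_i^{1+\alpha}/(\mu_i\rho_i^\alpha)$ over all real $n\geq0$ with $A\operatorname{diag}(\mu)^{-1}n\geq w$. The \emph{collapse error} is
\[
 E^r(t):=\norm{\widehat X^r(t)-\Pi\bigl(A\operatorname{diag}(\mu^r)^{-1}\widehat X^r(t)\bigr)}.
\]

\begin{corollary}[Full state space collapse]\label{cor:ssc}
Let $\alpha>0$. If $\widehat X^r(0)$ converges in distribution and $E^r(0)\to0$ in probability, then $\sup_{t\leq T}E^r(t)\to0$ in probability for every $T>0$.
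\end{corollary}

Shah, Tsitsiklis, and Zhong \cite{STZ} proved full state space collapse for $\alpha\geq1$. The new range is $0<\alpha<1$, where the second derivatives of the standard Lyapunov function blow up at the boundary of the orthant.

\subsection{Organization}

Earlier results are compared with ours in Section~\ref{sec:related}. Section~\ref{sec:proof} proves the two cycling theorems, the stability theorem, and the explicit bounds. The applications are proved in Section~\ref{sec:applications}. Section~\ref{sec:limitations} records extensions and remaining questions.

\section{Related work}\label{sec:related}

\paragraph{Adversarial routing.}
Awerbuch and Leighton \cite{AL} analyzed local balancing for multicommodity flows with spare capacity. Aiello, Kushilevitz, Ostrovsky, and Ros\'en \cite{AKOR} proved stability against subcritical adversarial traffic in static networks. Besides the single-commodity routing result, Anshelevich, Kempe, and Kleinberg \cite{AKK} treated critical load balancing with one or two commodities. Lim, Jung, and Andrews \cite{LJA} extended the subcritical theorem of \cite{AJS} to wireless interference. Without spare capacity, Liang and Modiano \cite{LM} obtained a queue bound of order $\sqrt t$ for Max-Weight. Sharifnassab, Tsitsiklis, and Golestani \cite{STG} bounded the distance between Max-Weight and its fluid model by the cumulative deviation of the arrivals from a constant rate. Their result has $\beta=1$ and a fixed set of schedules.

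Stability at critical load was already achievable by centralized algorithms that compute and imitate an offline solution; see Gamarnik \cite{Gamarnik} and Andrews and Zhang \cite{AZ05}. The question answered here concerns Max-Weight itself, which uses only current queue lengths and is local in the absence of interference.

Exponentially large Max-Weight queues under adversarial wireless rates were found by Andrews and Zhang \cite{AZ06}. Awerbuch, Brinkmann, and Scheideler \cite{ABS} gave strong buffer lower bounds for routing without admission control. Theorem~\ref{thm:explicit}(b) shows that two commodities, static unit capacities and, for $B=1$, constant traffic already force the order of our upper bound. The throughput guarantees closest to Theorem~\ref{thm:throughput} are those of \cite{ABS} and of Neely \cite{Neely}. Both bound the loss per round by a quantity that decreases with the buffer size but remains positive.

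\paragraph{Perceptron cycling and invariant regions.}
Amaldi and Hauser \cite{AH} extended the theorem of Block and Levin to inhomogeneous inequalities and bounded step coefficients, with explicit constants. Harks \cite{Harks} treated nonsymmetric coercive scores, and explained how \cite{AH} gives a bound linear in the score error in the symmetric case. For $\beta=1$, the cycling statement needed for Theorem~\ref{thm:main} is therefore essentially known, and the new step is the reduction from routing. Nonlinear scores and accumulated costs are not treated in these papers.

Invariant convex regions also underlie the analysis of error diffusion by Adler et al.\ \cite{Adler}. Barriers formed from finitely many affine functions appear in recent proofs of persistence for mass-action systems; see \cite{CRN} and the earlier approach of Craciun \cite{Craciun}. The use of a smoothed homogeneous Lyapunov function for stochastic estimates follows Dupuis and Williams \cite{DW}.

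\paragraph{Bandwidth sharing.}
Bonald and Massouli\'e \cite{BM} proved stability of $\alpha$-fair networks for $\ell<1$. Kang, Kelly, Lee, and Williams \cite{KKLW} proved \emph{multiplicative} state space collapse for every $\alpha>0$, in which the collapse error is divided by the size of the process. They also obtained a diffusion limit for $\alpha=1$ under a local traffic condition. Shah, Tsitsiklis, and Zhong \cite{STZ} removed the denominator for $\alpha\geq1$ by a maximal inequality. We follow this last step, with a new Lyapunov function.

\section{Proof of the cycling and stability theorems}\label{sec:proof}

\subsection{A finite cover and the proof of Theorem~\ref{thm:nonlinear}}

Let $U$ and $\varphi$ be as in Theorem~\ref{thm:nonlinear}. Homogeneity gives $\varphi(0)=0$ and $\nabla\varphi(0)=0$. By strict convexity, $\varphi$ is positive elsewhere, so $K:=\{\varphi\leq4\}$ is compact.

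\begin{lemma}[finite cover]\label{lem:cover}
There are $\delta_0>0$ and a maximum $\Psi$ of finitely many affine functions such that $\varphi<\Psi\leq\varphi+1$ on $K$ and the following holds. If $z\in K$ and $p$ is the slope of an affine piece attaining the maximum at $z$, then
\[
 \ip{p}{u}\leq0\qquad\text{for all }u\in U\text{ with }\ip{\nabla\varphi(z)}{u}\leq\delta_0.
\]
\end{lemma}

\begin{proof}
For $x\in K$, put $T_x(z):=\varphi(x)+\ip{\nabla\varphi(x)}{z-x}$ and $U_x:=\{u\in U:\ip{\nabla\varphi(x)}{u}>0\}$. Since $U$ is finite, there is $\delta_x>0$ with $\ip{\nabla\varphi(x)}{u}>\delta_x$ for all $u\in U_x$. The set
\[
 Z_x:=\{z\in K:\ip{\nabla\varphi(z)}{u}\leq\delta_x\text{ for some }u\in U_x\}
\]
is compact and does not contain $x$. Strict convexity makes $\varphi-T_x$ positive on $Z_x$. Choose $\eta_x\in(0,1]$ with $\varphi-T_x\geq\eta_x$ on $Z_x$. Then the open set
\[
 O_x:=\{z:\varphi(z)<T_x(z)+\eta_x\}
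\]
contains $x$ and is disjoint from $Z_x$.

Choose a finite set $F\subset K$ such that the sets $O_x$ with $x\in F$ cover $K$. Put
\[
 \Psi:=\max_{x\in F}(T_x+\eta_x),\qquad\delta_0:=\min_{x\in F}\delta_x.
\]
The covering property gives $\Psi>\varphi$ on $K$, and $T_x\leq\varphi$ gives $\Psi\leq\varphi+1$. Suppose that the piece of $x\in F$ attains the maximum at $z\in K$. Then $T_x(z)+\eta_x=\Psi(z)>\varphi(z)$, so $z\in O_x$ and hence $z\notin Z_x$. A vector $u\in U$ with $\ip{\nabla\varphi(z)}{u}\leq\delta_0$ therefore lies outside $U_x$. This is the assertion for $p=\nabla\varphi(x)$.
\end{proof}

We next turn one sublevel set of $\Psi$ into a Lyapunov function at all scales. Its smoothness is needed for the stochastic application.

\begin{proposition}[smooth Lyapunov function]\label{prop:gauge}
There are $\delta>0$ and a convex function $G\colon\R^N\to\R$, positively homogeneous of degree one, and positive and smooth away from zero, such that
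\[
 \ip{\nabla G(z)}{u}\leq0
 \qquad\text{whenever }z\neq0,\ u\in U,\ \ip{\nabla\varphi(z)}{u}\leq\delta\norm z^\beta.
\]
\end{proposition}

\begin{proof}
Let $\widetilde\Psi$ be the convolution of $\Psi$ with a smooth symmetric probability density supported in the ball of radius $\varepsilon$. It is smooth and convex, and Jensen's inequality gives $\widetilde\Psi\geq\Psi$. Choose $\varepsilon>0$ so small that $\widetilde\Psi(0)\leq3/2$ and that, whenever $\varphi(z)\leq2$ and $\norm{z'-z}\leq\varepsilon$,
\[
 z'\in K,\qquad
 |\ip{\nabla\varphi(z')-\nabla\varphi(z)}{u}|\leq\delta_0/2\quad\text{for all }u\in U.
\]
The closed convex set $S:=\{\widetilde\Psi\leq2\}$ contains zero in its interior. It does not meet $\{\varphi=2\}$, where $\widetilde\Psi>2$. Hence $S\subset\{\varphi<2\}$, and $S$ is compact. Let $G(z):=\inf\{s>0:z\in sS\}$ be its gauge.

For $z\in\partial S$, convexity gives $\ip{\nabla\widetilde\Psi(z)}{z}\geq\widetilde\Psi(z)-\widetilde\Psi(0)\geq1/2$. Apply the implicit function theorem to $\widetilde\Psi(z/G(z))=2$. It shows that $G$ is smooth away from zero and that $\nabla G(z)$ is a positive multiple of $\nabla\widetilde\Psi(z)$ on $\partial S$.

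Let $z\in\partial S$ and $\ip{\nabla\varphi(z)}{u}\leq\delta_0/2$. The vector $\nabla\widetilde\Psi(z)$ is an average of slopes of pieces that attain the maximum at points within distance $\varepsilon$ of $z$. Lemma~\ref{lem:cover} applies at all these points, so $\ip{\nabla G(z)}{u}\leq0$. Since $\nabla G$ and $\nabla\varphi$ are homogeneous of degrees $0$ and $\beta$, the proposition follows with $\delta:=\delta_0/(2\max_{z\in S}\norm z^\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonlinear}]
Choose $\lambda>0$ such that $(1+s)^{\beta-\gamma}\leq\delta s^\beta$ for all $s\geq\lambda$. If $\norm{z_{t+1}}\geq\lambda B$, then $\omega(B,z_{t+1})\leq\delta\norm{z_{t+1}}^\beta$. In that case, convexity and Proposition~\ref{prop:gauge} give
\[
 G(z_{t+1})-G(z_t)\leq\ip{\nabla G(z_{t+1})}{z_{t+1}-z_t}\leq0.
\]
Choose $g_1,g_2>0$ with $g_1\norm z\leq G(z)\leq g_2\norm z$ for all $z$. Induction on $t$ yields
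$g_1\norm{z_t}\leq G(z_t)\leq g_2\max\{\norm{z_0},\lambda B\}$.
\end{proof}

\subsection{Subspace reduction and the proof of Theorem~\ref{thm:cost}}

Let $\mathcal L$ be the finite family of subspaces $L\subset\R^N\times\R$ that are spanned by subsets of $U$ and do not contain $(0,1)$. It includes $\{0\}$. The projection onto $\R^N$ is injective on each $L\in\mathcal L$; denote its image by $\bar L$. Let $d(L)$ be the covolume of the lattice $\bar L\cap\Z^N$ in $\bar L$, with $d(\{0\})=1$. Define the thresholds
\[
 \eta_L:=\frac{(2R)^{\dim L}}{d(L)}\,B.
\]

\begin{claim}[growth of the thresholds]\label{clm:thresholds}
Every $L\in\mathcal L$ satisfies $d(L)\geq1$ and $B\leq\eta_L\leq(2R)^NB$. If $(u,c)\in U$ and $u$ has distance $s>0$ from $\bar L$, then $L':=L+\R(u,c)$ belongs to $\mathcal L$ and $s\,\eta_{L'}\geq2R\,\eta_L$.
\end{claim}

\begin{proof}
The number $d(L)^2$ is a nonzero Gram determinant of integer vectors, so $d(L)\geq1$. The projection of $L'$ has dimension $\dim L+1=\dim L'$, so $L'\in\mathcal L$. The lattice $(\bar L\cap\Z^N)+\Z u$ has covolume $s\,d(L)$ and is a full-rank sublattice of $\bar L'\cap\Z^N$. Hence $d(L')\leq s\,d(L)$, which gives the last assertion. Since $s\leq R$, induction on the dimension gives $d(L)\leq R^{\dim L}$. The bounds on $\eta_L$ follow.
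\end{proof}

For $z\in\R^N$, let $h_L(z)$ be the unique vector in $\bar L$ with
\begin{equation}\label{eq:h}
 \ip{h_L(z)}{v}=\ip zv+Hc\qquad\text{for all }(v,c)\in L.
\end{equation}
The map $h_L$ is affine, and its linear part is the orthogonal projection onto $\bar L$. Therefore
\[
 \Phi_L(z,\xi):=\norm z^2-\norm{h_L(z)}^2+2H\xi+\eta_L^2
\]
is convex, with gradient $2(z-h_L(z),H)$. Put $\Phi:=\max_{L\in\mathcal L}\Phi_L$. The choice $L=\{0\}$ and Claim~\ref{clm:thresholds} give
\begin{equation}\label{eq:sandwich}
 0\leq\Phi(z,\xi)-\norm z^2-2H\xi\leq(2R)^{2N}B^2.
\end{equation}

\begin{lemma}[removal of the score error]\label{lem:sign}
Suppose that $\Phi_L(z,\xi)=\Phi(z,\xi)$ and that $(u,c)\in U$ satisfies $\ip zu+Hc\leq B$. Then
\[
 \sigma:=\ip{z-h_L(z)}{u}+Hc\leq0.
\]
\end{lemma}

\begin{proof}
Comparison with $\Phi_{\{0\}}$ gives $\norm{h_L(z)}\leq\eta_L$. Consequently,
\begin{equation}\label{eq:sigma}
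 \sigma\leq B+R\eta_L\leq(R+1)\eta_L.
\end{equation}
Suppose that $\sigma>0$.

\emph{Case 1: $u\notin\bar L$.} Let $s$ and $L'$ be as in Claim~\ref{clm:thresholds}. By \eqref{eq:h}, the vector $h_{L'}(z)-h_L(z)\in\bar L'$ is orthogonal to $\bar L$ and has inner product $\sigma$ with $u$. Its norm is thus $\sigma/s$, and
\[
 \norm{h_{L'}(z)}^2=\norm{h_L(z)}^2+\sigma^2/s^2.
\]
The inequality $\Phi_{L'}(z,\xi)\leq\Phi_L(z,\xi)$, together with $s\leq R$ and $R\geq2$, now gives
\[
 \sigma^2\geq s^2\eta_{L'}^2-s^2\eta_L^2\geq3R^2\eta_L^2>(R+1)^2\eta_L^2.
\]
This contradicts \eqref{eq:sigma}.

\emph{Case 2: $u\in\bar L$.} There is a real $c'$ with $(u,c')\in L$, and \eqref{eq:h} gives $\sigma=H(c-c')$. If all costs are zero, then $\sigma=0$, a contradiction. Otherwise, choose a basis $(u_i,c_i)\in U$ of $L$. The vectors $u_i$ generate a sublattice of $\bar L\cap\Z^N$ of some index $q$. Hadamard's inequality and $d(L)\geq1$ give $q\leq R^N$. The vector $qu$ is an integer combination of the $u_i$, and $qc'$ is the same combination of the $c_i$. Thus $q(c-c')$ is a positive integer, and
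\[
 \sigma\geq H/R^N>(R+1)(2R)^NB\geq(R+1)\eta_L.
\]
This again contradicts \eqref{eq:sigma}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cost}]
Write $w_t:=(z_t,\xi_t)$, and choose $L$ with $\Phi_L(w_{t+1})=\Phi(w_{t+1})$. Lemma~\ref{lem:sign} gives $\ip{\nabla\Phi_L(w_{t+1})}{w_{t+1}-w_t}\leq0$. By convexity,
\[
 \Phi(w_{t+1})=\Phi_L(w_{t+1})\leq\Phi_L(w_t)\leq\Phi(w_t).
\]
Hence $\Phi(w_t)\leq\Phi(w_0)$ for all $t$, and \eqref{eq:sandwich} completes the proof.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:explicit}(a)}

Define the finite sets
\[
 U_0:=\bigcup_e(M_e-M_e),\qquad
 U_1:=U_0\cup\Bigl\{\sum_ed_eb_e:\ d\in D,\ b_e\in M_e\text{ for all }e\Bigr\}.
\]
Every $u\in U_0$ is integral and satisfies $\norm u\leq2$ and $\norm u_1\leq4$. Without interference, $U_1=U_0$.

\begin{lemma}[reduction]\label{lem:reduction}
Suppose that the choices of round $t$ satisfy \textup{(M1)--(M3)}, and let $y\in Y_t$. Then $v:=\sum_ex_eb_e-y$ satisfies
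\[
 \norm v_\infty\leq m,\qquad
 v\in\cone\{u\in U_1:\ip{f(Q_t)}{u}\leq\Delta_t\}.
\]
\end{lemma}

\begin{proof}
Both assertions are preserved by convex combinations. We may therefore assume that $y=\sum_er_e^*b_e^*$ with $r^*\in\mathcal R_t$ and $b_e^*\in M_e$. In a fixed coordinate, the entries of $x_eb_e$ and $r_e^*b_e^*$ either both lie in $[0,1]$ or both lie in $[-1,0]$. This proves the norm bound. Next,
\[
 v=\sum_er_e^*\,(b_e-b_e^*)
  +\Bigl[\sum_e(r_e-r_e^*)b_e\Bigr]
  +\sum_e(r_e-x_e)(-b_e).
\]
Each vector $b_e-b_e^*\in U_0$ has score at most $\Delta_t$ by (M1). The bracket is a single element of $U_1$ by \eqref{eq:rates}, and its score is $\sum_e(r_e^*-r_e)W_e\leq\Delta_t$ by (M2). Finally, $-b_e\in U_0$ has score $W_e$. By (M3), this is at most $\Delta_t$ whenever the coefficient $r_e-x_e$ is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $y_t$ and $P_t$ from \eqref{eq:feasible} and put $z_t:=Q_t-P_t$. Then $z_0=Q_0$ and $z_{t+1}-z_t=\sum_ex_eb_e-y_t$. Lemma~\ref{lem:reduction} describes this increment and gives
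\begin{equation}\label{eq:close}
 \norm{z_{t+1}-Q_t}_\infty\leq B+m.
\end{equation}
Put $h:=\theta+\sqrt N(B+m)$. Then $\norm{z_{t+1}-Q_t}\leq h$, and hence $\Delta_t\leq2^\beta\omega(h,z_{t+1})$. Let $C_1:=2^\beta+c_f\max_{u\in U_1}\norm u$. By \eqref{eq:modulus}, every $u\in U_1$ with $\ip{f(Q_t)}{u}\leq\Delta_t$ satisfies
\[
 \ip{f(z_{t+1})}{u}\leq C_1\,\omega(h,z_{t+1})\leq\omega(C_1^{1/\gamma}h,z_{t+1}).
\]
The function $\varphi(z):=\sum_i|z_i|^{1+\beta}/(1+\beta)$ has gradient $f$ and meets the assumptions of Theorem~\ref{thm:nonlinear}. That theorem gives $\sup_t\norm{z_t}\leq C(\norm{Q_0}+C_1^{1/\gamma}h)$. Since $\norm{Q_t}\leq\norm{z_t}+\sqrt NB$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}(a)]
Now $f(z)=z$, $\Delta_t=\theta$ and $U_1=U_0$. By \eqref{eq:close}, every $u\in U_0$ with $\ip{Q_t}{u}\leq\theta$ satisfies $\ip{z_{t+1}}{u}\leq\theta+4(B+m)$. Theorem~\ref{thm:cost}, with zero costs and $R=2$, gives
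\[
 \norm{z_t}\leq\norm{Q_0}+4^N\bigl(\theta+4(B+m)\bigr).
\]
It remains to use $\norm{Q_t}_\infty\leq\norm{z_t}+B$.
\end{proof}

\subsection{Why an exponential factor is necessary}\label{subsec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}(b)]
There are two commodities, with destinations $T_0$ and $T_1$. Indices of commodities and destinations are read modulo two. For each level $j=1,\ldots,n$, take four new nodes and the path
\[
 s_j\to p_j\to q_j\to v_j\to T_j.
\]
For $j\geq2$, add four \emph{connectors}
\[
 s_{j-1}\to s_j,\qquad p_j\to T_{j-1},\qquad
 s_{j-1}\to q_j,\qquad v_j\to T_{j-1}.
\]
They offer the traffic of level $j-1$ two detours, one through $s_j\to p_j$ and one through $q_j\to v_j$. The graph is acyclic, has maximum out-degree at most three, and has the stated numbers of queues and edges. All capacities equal one.

For $j\geq2$, inject one packet of commodity $j$ at $s_j$ in every round. At $s_1$, inject $B$ packets of commodity $1$ in every $B$th round. Forwarding along the $n$ paths keeps every queue at most $B$, so the adversary is $B$-feasible. By part (a), the queues of the threshold rule are bounded.

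We first show that, from some round on, all connectors are idle and every path edge of level $j$ sends a packet of commodity $j$ in every round. We use downward induction on $j$. Assume that the connectors leaving $s_j$ are eventually idle, which is vacuous for $j=n$.

Up to round $t$, at least $t-B$ packets of commodity $j$ are injected at $s_j$. Since their queue is bounded, $s_j\to p_j$ sends commodity $j$ in all but finitely many rounds. This edge has no capacity to spare, so the connector entering $s_j$, if any, is eventually idle.

Packets of commodity $j$ that reach $T_{j-1}$ stay there forever, so only finitely many do. Hence $p_j\to q_j$ eventually sends commodity $j$ in every round. This uses up the inflow of $p_j$, and the connector leaving $p_j$, if any, is eventually idle. The argument for $s_j$ now applies to $q_j$, and the argument for $p_j$ applies to $v_j$. In particular, both connectors leaving $s_{j-1}$ are eventually idle if $j\geq2$. This completes the induction.

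Consider any sufficiently late round, and let $h_j$ be the length of the queue $(s_j,j)$. It is the sum of the four differentials of commodity $j$ along its path, each of which is at least $\tau$. Thus $h_j\geq4\tau$.

Let $j\geq2$. Along either detour, the differentials of commodity $j-1$ sum to $h_{j-1}$. They are less than $\tau$ on the two idle connectors. Commodity $j-1$ therefore has differential at least $h_{j-1}-2\tau$ on each of $s_j\to p_j$ and $q_j\to v_j$. These edges select commodity $j$, so its differentials there are at least as large. Adding the other two path edges gives
\[
 h_j-2\tau\geq2(h_{j-1}-2\tau).
\]
Finally, choose a late round immediately after an injection at $s_1$. Over the next $B-1$ rounds, $h_1$ drops by $B-1$ and remains at least $4\tau$. In the chosen round we thus have $h_1-2\tau\geq2\tau+B-1\geq B+\tau$, and so $h_n\geq2^{n-1}(B+\tau)$.
\end{proof}

\section{Applications}\label{sec:applications}

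\subsection{Exact throughput with finite buffers}

We charge a cost of one for each discarded unit and apply Theorem~\ref{thm:cost}.

\begin{proof}[Proof of Theorem~\ref{thm:throughput}]
Suppose that all queues are at most $H$ at the start of a round. A queue that receives data is at least $m$ below the sending queue, and it receives at most $m$ units. All queues are therefore at most $H$ after the transmissions, and the admission rule preserves this bound.

Let $Q_t^*\in[0,B]^N$ be the offline queues and $y_t\in Y_t$ the offline transmissions. Let $d_t,d_t^*\geq0$ be the vectors of data discarded online and offline in round $t$. Put
\[
 z_t:=Q_t-Q_t^*,\qquad
 \xi_t:=\sum_{s<t}\sum_i(d_{s,i}-d_{s,i}^*),\qquad
 U:=(U_0\times\{0\})\cup\{\pm(-\one_i,1):1\leq i\leq N\}.
\]
We split each round into two steps and check that both are admissible with tolerance $B':=5(B+m)$.

The transmission step leads from $(z_t,\xi_t)$ to $(z',\xi_t)$, where $z':=z_t+\sum_ex_eb_e-y_t$. By Lemma~\ref{lem:reduction}, $\norm{z'-Q_t}_\infty\leq B+m$, and $z'-z_t$ is a nonnegative combination of vectors $u\in U_0$ with $\ip{Q_t}{u}\leq m$. These vectors satisfy $\ip{z'}{u}\leq m+4(B+m)\leq B'$.

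The admission step leads to $(z_{t+1},\xi_{t+1})$ and has increment
\[
 \sum_i(d_{t,i}-d_{t,i}^*)(-\one_i,1).
\]
If the $i$th coefficient is positive, then queue $i$ discards data, so $Q_{t+1,i}=H$. The vector $(-\one_i,1)$ then has score $H-z_{t+1,i}=Q_{t+1,i}^*\leq B$. If the coefficient is negative, we use $(\one_i,-1)$, whose score is $z_{t+1,i}-H\leq0$.

Since $H>3\cdot8^NB'$, Theorem~\ref{thm:cost} applies with $R=2$. It gives
\[
 \xi_t\leq\frac{16^N\cdot25(B+m)^2}{2H}\leq2^N(B+m)\leq H.
\]
Every injected unit is delivered, discarded or stored, and the online rule stores at most $NH$. This proves the bound on deliveries.
\end{proof}

Exponential buffers are necessary for this rule. The argument of Subsection~\ref{subsec:lower} remains valid if finitely many packets are discarded. On that network, the rule with an integer buffer size $H<2^{n-1}(B+m)$ must therefore discard infinitely many packets, while the offline schedule discards none.

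\subsection{Bandwidth sharing in heavy traffic}

An $\alpha$-fair allocation takes infinitely many values. Nevertheless, its drift decomposes into finitely many directions of nonpositive score. Put $\hat\rho:=\rho/\ell$, so that $A\hat\rho\leq\bar c$.

\begin{lemma}[decomposition of the drift]\label{lem:fair}
There is a finite set $U\subset\R^I$, depending only on $A$, such that for every state $n$,
\[
 \hat\rho-\Lambda(n)\in\cone\{u\in U:\ip pu\leq0\},
 \qquad\text{where }p_i:=\kappa_i(n_i/\hat\rho_i)^\alpha.
\]
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda(n)$, and let $S$ be the set of resources saturated by $\Lambda$. The vector $\hat\rho-\Lambda$ belongs to the polyhedral cone
\[
 \mathcal C:=\{u:\ (Au)_j\leq0\text{ for }j\in S,\quad
 u_i\geq0\text{ if }\hat\rho_i\geq\Lambda_i,\quad
 u_i\leq0\text{ if }\hat\rho_i<\Lambda_i\}.
\]
There are finitely many cones of this form. Let $U$ contain a finite generating set of each. It suffices to prove $\ip pu\leq0$ for all $u\in\mathcal C$.

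If $n_i>0$, then $\Lambda_i>0$, because the marginal utility is infinite at zero. The optimality conditions give multipliers $q\geq0$, supported on $S$, with
\[
 \kappa_i(n_i/\Lambda_i)^\alpha=(A^{\mathsf T}q)_i\qquad\text{whenever }n_i>0.
\]
For such $i$, we have $p_i\leq(A^{\mathsf T}q)_i$ if $\hat\rho_i\geq\Lambda_i$, and the reverse inequality otherwise. In both cases, $p_iu_i\leq(A^{\mathsf T}q)_iu_i$. If $n_i=0$, then $p_i=0$ and $u_i\geq0$, so the same inequality holds. Summing gives $\ip pu\leq\ip{q}{Au}\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fair}]
By compactness, it suffices to treat a neighborhood of one parameter pair. The positive constants $c_1,c_2,\ldots$ below are uniform on this neighborhood.

Use the coordinates $z_i:=n_i/\mu_i$, in which the drift is $\rho-\Lambda(n)$. Then $p_i=k_iz_i^\alpha$, where $k_i:=\kappa_i(\mu_i/\hat\rho_i)^\alpha$ depends continuously on the parameters. Let $k^0$ be its value at the given pair. Add the vectors $-\one_i$ to the set $U$ of Lemma~\ref{lem:fair}, and apply Proposition~\ref{prop:gauge} with $\beta=\alpha$ and
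\[
 \varphi(z):=\sum_ik_i^0|z_i|^{1+\alpha}/(1+\alpha).
\]
On a small enough neighborhood, $|\ip{\nabla\varphi(z)-p}{u}|\leq\delta\norm z^\alpha$ for all $z\geq0$ and $u\in U$. Hence $V:=G^2$ satisfies $\ip{\nabla V(z)}{u}\leq0$ whenever $u\in U$ and $\ip pu\leq0$. In particular, at every state,
\begin{equation}\label{eq:V}
 \ip{\nabla V(z)}{\hat\rho-\Lambda(n)}\leq0,\qquad\nabla V(z)\geq0.
\end{equation}

The function $V$ is bounded above and below by positive multiples of $\norm z^2$. Its Hessian away from zero is homogeneous of degree zero, so $\nabla V$ is globally Lipschitz, with $\nabla V(0)=0$. Euler's identity $\ip{\nabla V(z)}{z}=2V(z)$ bounds $\norm{\nabla V(z)}$ below by a positive multiple of $\norm z$. Since $\nabla V(z)\geq0$ and $\hat\rho>0$, we obtain
\[
 c_1\norm z\leq\ip{\nabla V(z)}{\hat\rho}\leq c_2\norm z.
\]
The jump sizes and jump rates are uniformly bounded. Let $\mathcal A$ be the generator. Taylor's formula, the identity $\rho=\hat\rho+(\ell-1)\hat\rho$, and \eqref{eq:V} give
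\begin{equation}\label{eq:drift}
 \mathcal AV(z)\leq c_3+(\ell-1)\ip{\nabla V(z)}{\hat\rho}.
\end{equation}

Put $\varepsilon:=(\ell-1)^+$. By \eqref{eq:drift} and the arithmetic--geometric mean inequality,
\[
 \mathcal AV\leq\frac{V+F}{T},\qquad F:=c_4(T+\varepsilon^2T^2).
\]
Thus $e^{-t/T}(V(z(t))+F)$ is a nonnegative supermartingale. Its maximal inequality shows that $V(z(t))$ reaches a level $v>0$ by time $T$ with probability at most $e\,(V(z(0))+F)/v$. This proves \eqref{eq:maximal}.

If $\ell<1$, then \eqref{eq:drift} gives $\mathcal AV\leq c_3-c_1(1-\ell)\norm z$. The chain is irreducible, so it is positive recurrent by Foster's criterion. Dynkin's formula yields
\[
 c_1(1-\ell)\,\frac1T\int_0^T\mathbb E\norm{z(t)}\,dt\leq c_3+\frac{V(z(0))}{T}.
\]
Letting $T\to\infty$ and applying Fatou's lemma proves the stationary bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ssc}]
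The multiplicative state space collapse theorem \cite[Theorem~5.1]{KKLW} states that, under the assumptions of the corollary and for every $\alpha>0$,
\[
 \frac{\sup_{t\leq T}E^r(t)}{\max\{1,\sup_{t\leq T}\norm{\widehat X^r(t)}\}}
 \longrightarrow0\qquad\text{in probability}.
\]
The loads satisfy $\ell^r-1=O(1/r)$. Condition on the initial state and apply \eqref{eq:maximal} with horizon $r^2T$ and level $rx$. For all large $r$ and all $x,M>0$,
\[
 \mathbb P\Bigl(\sup_{t\leq T}\norm{\widehat X^r(t)}\geq x\Bigr)
 \leq\mathbb P\bigl(\norm{\widehat X^r(0)}>M\bigr)+\frac{C'(M^2+T+T^2)}{x^2},
\]
with $C'$ independent of $r$. The denominators are therefore tight, and the numerators tend to zero in probability.
\end{proof}

\section{Limitations, Generalizations and Open Problems}\label{sec:limitations}

\paragraph{Small relative errors.}
Theorem~\ref{thm:main} remains true with the larger tolerance $\Delta_t=\omega(\theta,Q_t)+\frac\delta2\norm{Q_t}^\beta$, where $\delta$ is the constant of Proposition~\ref{prop:gauge} for $U_1$. Indeed, the scores at $z=z_{t+1}$ are then at most $C_1\omega(h,z)+\frac\delta2(\norm z+h)^\beta$. This is at most $\delta\norm z^\beta$ once $\norm z$ exceeds a fixed multiple of $h$, which is all that the proof of Theorem~\ref{thm:nonlinear} uses. A sufficiently accurate multiplicative approximation of the maximum-weight schedule thus loses no capacity.

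\paragraph{Load balancing with many commodities.}
The proof of Theorem~\ref{thm:main} does not use the signs of $a_t$ or $Q_t$. Consider commodities without destinations, and an adversary who inserts and removes jobs, as in \cite{AKK}. For $\beta=1$, subtracting the average load of each commodity leaves all differentials unchanged. Hence, for any number of commodities, local balancing keeps the deviations from the averages bounded whenever some schedule does.

\paragraph{Rate sets, weights and delays.}
Assumption \eqref{eq:rates} cannot simply be omitted. With infinitely many rates, an adversary can defeat every deterministic online scheduler, even at a single server \cite{AZ05}. Our argument uses homogeneity of the weights and does not cover logarithmic weights. The results bound queue lengths, and do not bound the delay of an individual packet.

\paragraph{Explicit constants.}
For $\beta\neq1$, the constant in Theorem~\ref{thm:main} comes from a finite cover and is not explicit. The same is true of the constant in Theorem~\ref{thm:fair}. The lower bound in Theorem~\ref{thm:explicit} uses directed links, and we do not determine the order of the constant for undirected networks.

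\paragraph{Diffusion limits.}
Theorem~\ref{thm:fair} and Corollary~\ref{cor:ssc} control the size of the process and its distance from the invariant manifold. They do not establish the diffusion limit for $\alpha\neq1$ proposed in \cite{KKLW}. That would also require, among other things, uniqueness for a reflected Brownian motion in a cone that is in general not polyhedral.

\section*{AI usage}
This paper was written by an AI system. The accounts of earlier work on routing and bandwidth sharing are given from memory and were not rechecked against the originals. Apart from textbook facts, the only cited result used in a proof is the theorem from \cite{KKLW} stated in the proof of Corollary~\ref{cor:ssc}.

\end{document}
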